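# A (3+ε)-approximation for the hypertree widths of minor-free hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fomin, Golovach and Thilikos approximated the generalized and fractional hypertree width of hypergraphs with $H$-minor-free incidence graphs within an unspecified factor $c_H$. We replace $c_H$ by $3+\varepsilon$, for every fixed $H$ and $\varepsilon>0$. The main step is to compute a polynomial-size family of almost optimal separators that contains a hitting set for every bramble. The same family approximates the value of the treewidth of an $H$-minor-free graph within $1+\varepsilon$. The best previous ratios for treewidth that do not depend on $H$ were $10^{21}+1$ in general and $3/2$ for planar graphs.

## 1. Introduction

Hypergraphs have no empty hyperedges and no isolated vertices. The *incidence graph* $G$ of a hypergraph $\mathcal H$ has the vertices and hyperedges of $\mathcal H$ as its *nodes*, with $v$ adjacent to $e$ when $v\in e$. Connectivity, neighbourhoods and tree decompositions of $\mathcal H$ refer to its primal graph, in which two vertices are adjacent if they share a hyperedge.

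A *weighting* is a map $y:E(\mathcal H)\to\mathbb Q_{\ge0}$. We write $y(R)=\sum_{e\in R}y(e)$, and $|y|$ for the total weight. The weighting *covers* a vertex $v$ if $\sum_{e\ni v}y(e)\ge1$.

The *fractional hypertree width* $\mathrm{fhw}(\mathcal H)$ is the least $k$ for which some tree decomposition has every bag covered by a weighting of weight at most $k$. Requiring integral weightings gives the *generalized hypertree width* $\mathrm{ghw}$. For the *hypertree width* $\mathrm{hw}$, the tree is also rooted, and each bag must contain every vertex that is covered by its integral weighting and occurs in its subtree. Thus $\mathrm{fhw}\le\mathrm{ghw}\le\mathrm{hw}$.

### Previous results

The main theorem of Fomin, Golovach and Thilikos [7] is a polynomial-time $c_H$-approximation of ghw and fhw when $G$ is $H$-minor-free. They also prove $\mathrm{ghw}\le c_H\cdot\mathrm{fhw}$. The constant $c_H$ comes from the graph minor structure theorem. Korchemna, Lokshtanov, Saurabh, Surianarayanan and Xue [13] approximate fhw within $O(\mu\log\mathrm{fhw})$, where $\mu$ is the degeneracy of $G$. To our knowledge, no constant ratio independent of $H$ was known for any of the three widths.

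Treewidth of $H$-minor-free graphs is a special case (see Section 6). For it, the following were known.

- Feige, Hajiaghayi and Lee [6] obtained the ratio $O(|V(H)|^2)$.
- Gorsky, Stamoulis, Thilikos and Wiederrecht [9] obtained a ratio linear in the genus of $H$.
- Marx, Pilipczuk and Węgrzycki [14] recently obtained the first ratio independent of $H$, namely $10^{21}+1$.
- For planar graphs the best ratio we know of is $3/2$, due to Seymour and Thomas [17].

### New results

It suffices to exclude a complete graph $K_h$. Fix $h$ and $\varepsilon>0$. All our algorithms are deterministic and run in time $n^{f(h,\varepsilon)}$ on inputs of size $n$.

**Theorem 1.** Given a hypergraph with $K_h$-minor-free incidence graph, one can compute in polynomial time a fractional hypertree decomposition, a generalized hypertree decomposition and a hypertree decomposition, each of width at most $3+\varepsilon$ times the respective optimum.

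**Theorem 2.** Every such hypergraph satisfies $\mathrm{ghw}\le\mathrm{hw}\le(9+\varepsilon)\,\mathrm{fhw}+C$, where $C$ depends only on $h$ and $\varepsilon$.

**Theorem 3.** Given a $K_h$-minor-free graph $\Gamma$, one can compute in polynomial time an integer between $\mathrm{tw}(\Gamma)$ and $(1+\varepsilon)\,\mathrm{tw}(\Gamma)$. One can also compute a tree decomposition whose bags have size at most $(3+\varepsilon)(\mathrm{tw}(\Gamma)+1)$.

The ratio $1+\varepsilon$ in Theorem 3 is for the value only. Unlike in [14], the exponent of our running time depends on $h$.

Bonnet [3] proved that treewidth of cubic graphs is NP-hard to approximate within any constant. Viewed as a hypergraph, a cubic graph has a subcubic incidence graph, and all three of its widths are $\Theta(\mathrm{tw})$. So unless P = NP, Theorem 1 does not extend to incidence graphs of bounded degree, and its running time cannot be made polynomial in $h$.

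A *bramble* of $\mathcal H$ is a family of nonempty connected vertex sets such that for any two members some hyperedge meets both. A set *hits* the bramble if it meets every member. Theorems 1–3 follow from the next result.

**Theorem 4.** There are a constant $C=C(h,\varepsilon)$ and a polynomial-time algorithm that, given $\mathcal H$ with $K_h$-minor-free incidence graph, outputs a family $\mathcal F$ of vertex sets, each with a cover, such that every bramble is hit by a member of $\mathcal F$. The algorithm has two modes.

- In *fractional mode*, the covers have weight at most $(1+\varepsilon)\,\mathrm{fhw}(\mathcal H)+C$.
- In *integral mode*, the covers are integral and have weight at most $\min\{(1+\varepsilon)\,\mathrm{ghw}(\mathcal H),\ (3+\varepsilon)\,\mathrm{fhw}(\mathcal H)\}+C$.

### Outline

A bramble points to one almost-embedded piece of $G$. The cost of covering defines a metric on the faces of that piece, and the members of $\mathcal F$ come from unions of boundedly many shortest paths in this metric. A bramble hit by no member chooses a side of every cut contained in such a union, and this choice is linear over $\mathbb F_2$. We show that the choice extends linearly to all cuts of an optimal decomposition. This is impossible, because the whole vertex set is chosen and no single vertex is.

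The argument is a discrete relative of Birkhoff's replacement of sweepouts by broken geodesics, and of Almgren's use of cycles modulo 2. The treatment of apex hyperedges follows [7]. The passage from separators to decompositions is the Robertson–Seymour recursion, in the form used in [1, 12].

## 2. Preliminaries

Fix $\eta\le\varepsilon/24$ such that $1/\eta\ge10$ is an integer, and put
$$L=5/\eta,\qquad \lambda=2L+6 .$$
Constants may depend on $h$ and $\eta$. Fix a mode. In integral mode, weightings are integral unless stated otherwise, and $w=\mathrm{ghw}(\mathcal H)$. In fractional mode, $w=\mathrm{fhw}(\mathcal H)$.

For $Y\subseteq V(G)$, let $[Y]$ be the set of vertices of $\mathcal H$ that belong to $Y$ or to a hyperedge in $Y$. Then $[Y]$ is covered by $|Y|$ hyperedges, and every node of $Y$ is deleted or isolated in $G-[Y]$.

The first lemma uses low-outdegree orientations, as in [2].

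**Lemma 5.** One can compute in polynomial time a family $\mathcal X$ of vertex sets, each with a cover, such that:

1. for $0\le j\le L$, every union of $j$ hyperedges is in $\mathcal X$ with a cover of weight at most $j$;
2. every set with a cover of weight at most $L$ lies in a member of $\mathcal X$ whose cover has weight at most $L+1$.

*Proof.* In integral mode the sets in item 1 suffice. Consider fractional mode. Since $G$ is $K_h$-minor-free, it has bounded degeneracy, and hence an orientation with outdegree at most a constant $\Delta$. Put $b=2\Delta(L+1)$.

Let $y$ cover $X$, with $|y|\le L$, and let $y'=\lfloor by\rfloor/b$. At each vertex, the out-neighbours lose total weight at most $\Delta/b=1/(2L+2)$ in this rounding. Let $X_0$ consist of the vertices of $X$ whose in-neighbours have total $y$-weight more than $1/(2L+2)$. Each hyperedge is an in-neighbour of at most $\Delta$ vertices, so $|X_0|\le bL$. It follows that
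$$X\subseteq X':=X_0\cup\Big\{v:\sum_{e\ni v}y'(e)\ge \tfrac{L}{L+1}\Big\}.$$
The weighting $\frac{L+1}{L}y$ covers $X'$. There are polynomially many possible pairs $(X_0,y')$. We enumerate them and cover each resulting set optimally by linear programming. ∎

We use the graph minor structure theorem [15] in its algorithmic form [5, 8]. The *torso* $G_t$ of a bag $V_t$ is obtained from $G[V_t]$ by turning each intersection with a neighbouring bag into a clique.

**Structure theorem.** There are a constant $a=a(h)$ and a polynomial-time algorithm that computes, for a $K_h$-minor-free graph $G$, a tree decomposition $(V_t)$ in which neighbouring bags share at most $a$ nodes. For each $t$ it also computes a set $\Omega_t\subseteq V_t$ of at most $a$ *apices*, and a representation $G_t-\Omega_t=G^0\cup G^1\cup\dots\cup G^p$ with $p\le a$, such that the following hold.

- $G^0$ is embedded in a surface of Euler genus at most $a$.
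- The *vortices* $G^1,\dots,G^p$ are pairwise disjoint. They correspond to disjoint closed discs whose interiors avoid $G^0$.
- The boundary of the disc of $G^i$ meets $G^0$ exactly in $V(G^0)\cap V(G^i)$, say in $x_1,\dots,x_s$ in cyclic order. The vortex has a path decomposition $B_1,\dots,B_s$ with $x_j\in B_j$ and $|B_j|\le a$.

We may assume $s\ge2$ for every vortex, by moving the other vortices into $\Omega_t$ and increasing $a$. Call $t$ *trivial* if $|V(G^0)|\le1$. In that case $|V_t|\le a+1$.

## 3. A metric on the faces of a piece

Throughout Sections 3 and 4 we fix a nontrivial $t$.

Add to $G^0$ the *ring edges* $x_jx_{j+1}$ (indices modulo $s$) along the boundary of each disc, allowing parallel edges. Add further edges outside the discs to make the graph connected. Capping the faces with discs gives a connected loopless multigraph $F$, cellularly embedded with Euler genus at most $a$. Each vortex disc is a face of $F$.

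We identify the edges of $F$ with those of its dual $F^*$. An edge set $D$ is regarded as a subgraph of $F^*$, and its *components* are taken there. We write $\Phi(D)$ for the set of faces incident with $D$. For $A\subseteq V(F)$, the *cut* $\delta(A)$ is the set of edges of $F$ with exactly one endpoint in $A$. Sets are added modulo 2. We use two standard facts, the first of which follows from Euler's formula.

- **(F1)** Every cut has even degree at every face. The space of edge sets with all degrees in $F^*$ even, modulo the cuts, has dimension at most $a$.
- **(F2)** For $x\in V(F)$, the edges of $\delta(x)$, in their cyclic order around $x$, form a closed trail of $F^*$.

A *link* is a path in $G-[\Omega_t]$ with two distinct ends in $V_t$ and no internal node in $V_t$. Its ends are adjacent in $G_t-\Omega_t$. The links *of* an edge of $G^0$ are the links between its endpoints. The added edges of $F$ have no links.

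A set $X\subseteq V(\mathcal H)$ *blocks* an edge of $F$ if it meets all links of that edge. It blocks an edge set if it blocks each of its edges. For example, $[\{x\}]$ blocks $\delta(x)$. A weighting *pays for* $D$ if the set of vertices that it covers blocks $D$.

Let $R(d)$ be the set of hyperedges that contain a vertex of some link of $d$, and let $R(D)=\bigcup_{d\in D}R(d)$. No hyperedge in $R(d)$ is an apex.

Form an auxiliary graph on the faces as follows. Whenever two faces are joined by a path of $F^*$ that is blocked by some $X\in\mathcal X$, join them by an edge whose length is the weight of the cover of $X$. Let $\operatorname{dist}$ be the shortest-path pseudometric of this graph. By taking unions along a shortest path, we compute for any two distinct faces $f,f'$ a path $P_{ff'}$ between them in $F^*$, and a set $X_{ff'}$ that blocks it and has a cover of weight at most $\operatorname{dist}(f,f')$.

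**Lemma 6.**

- (a) The two faces of an edge $d$ are at distance at most 1, and at distance 0 if $R(d)=\emptyset$.
- (b) If $R(d)\cap R(d')\neq\emptyset$, then each face of $d$ is within distance 3 of each face of $d'$.
- (c) If $y$ pays for a path $P$ of $F^*$ and $y(R(P))\le L$, then the ends of $P$ are at distance at most $L+1$.

*Proof.* (a) An edge at $x$ is blocked by $[\{x\}]$. If $R(d)=\emptyset$, then $d$ has no links and is blocked by $\emptyset$.

(b) Let $e\in R(d)\cap R(d')$. Step from $e$ onto a link of $d$ and follow it. This shows that some endpoint $x$ of $d$ either equals $e$, or is joined to $e$ by a path in $G-[\Omega_t]$ with no internal node in $V_t$. Choose $x'$ for $d'$ in the same way. Whether or not $e\in V_t$, the nodes $x$ and $x'$ are at distance at most 2 in $G_t-\Omega_t$.

If two vertices $z,z'$ of $F$ are adjacent in $G^0$, then $\delta(z)$ and $\delta(z')$ share an edge. If they lie in the same vortex, then $\delta(z)$ and $\delta(z')$ share a face. If $x$ and $x'$ have a common neighbour outside $V(F)$, then they lie in the same vortex. By (F2), $d$ and $d'$ therefore lie in a connected union of at most three sets $\delta(z)$. Three hyperedges block this union.

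(c) The restriction of $y$ to $R(P)$ still pays for $P$. Apply Lemma 5. ∎

Call $D\subseteq E(F)$ *$\kappa$-thin* if the following holds for all $D'\subseteq D$ and $N\subseteq\Phi(D')$. There is a graph $J$, on a set of faces containing $N$, that has no more components than $D'$ and satisfies
$$\sum_{ff'\in E(J)}\operatorname{dist}(f,f')\le\kappa+\lambda|N| .$$

One hyperedge may help to block many distant parts of a dual path. The next lemma uses such hyperedges as shortcuts, so that each is charged only once.

**Lemma 7.** If $y$ pays for $D$, then $D$ is $(1+\eta)|y|$-thin. In integral mode, if a fractional weighting $y$ pays for $D$, then $D$ is $3|y|$-thin.

*Proof.* Fix $D'$ and $N$. In each component of $D'$ that meets $N$, choose a root in $N$. Initially $J$ consists of these roots. We maintain a set $U$ of charged hyperedges, initially empty, with the following invariant: every member of $U$ belongs to $R(d)$ for some edge $d$ whose faces are within distance $L+2$ of $V(J)$.

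We connect the remaining faces $f\in N$ to $J$ one at a time. Take a path in $D'$ from $f$ to its root. Stop it just before the first edge $d$ with $R(d)\cap U\ne\emptyset$, if there is one. Let the resulting path have faces $f=f_0,\dots,f_k$ and edges $d_1,\dots,d_k$. By the invariant and Lemma 6(b), we can join $f_k$ to $J$ with length at most $L+5$.

We now travel from $f_0$ to $f_k$ by jumps, adding each jump to $J$. Suppose we are at $f_i$.

- If $y(R(\{d_{i+1},\dots,d_k\}))\le L$, jump to $f_k$. This has length at most $L+1$.
- Otherwise let $I=\{d_{i+1},\dots,d_j\}$ be the shortest initial segment with $y(R(I))>L$. By Lemma 6(a,c), all faces of $I$ are within distance $L+2$ of $f_i$. Let $l\ge j$ be the last index with $R(d_l)\cap R(I)\ne\emptyset$. Jump to $f_l$ and add $R(I)$ to $U$. By Lemma 6(b), this jump has length at most $L+5\le(1+\eta)\,y(R(I))$.

The invariant is preserved. By the stopping rule and the choice of $l$, the sets $R(I)$ are pairwise disjoint over the whole process. So jumps of the second kind have total length at most $(1+\eta)|y|$. The other edges contribute at most $2L+6=\lambda$ per face of $N$.

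For the second statement, use the threshold 0 in place of $L$ in the two rules. Every $d\in D$ with $R(d)\ne\emptyset$ has $y(R(d))\ge1$. So a jump of the first kind has length 0. In a jump of the second kind, $y(R(I))\ge1$, and only the last edge of $I$ has a link. By Lemma 6(a,b), the invariant is preserved and the jump has length at most $3\le 3y(R(I))$. ∎

A *$\kappa$-sweep* of $F$ is a rooted tree with a set $A_i\subseteq V(F)$ at each node $i$, such that:

- the root has the set $V(F)$, and each leaf has a set of size at most 1;
- for each inner node $i$, the set $A_i$ is the disjoint union of the sets of its children, and $D_i=\bigcup_{j\text{ child of }i}\delta(A_j)$ is $\kappa$-thin.

**Lemma 8.** $F$ has a $\kappa$-sweep if $\kappa\ge(1+\eta)w$. In integral mode it also has one if $\kappa\ge3\,\mathrm{fhw}(\mathcal H)$.

*Proof.* Take a rooted optimal decomposition of $\mathcal H$, for $w$ or for fhw respectively. For every node $z$ of $G$, attach a new leaf $\ell_z$ with bag $[\{z\}]$ to a bag containing $[\{z\}]$. Let $A_i$ consist of those $x\in V(F)$ for which $\ell_x$ lies in the subtree of $i$.

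Let $j$ be a child of $i$. Every link of an edge of $\delta(A_j)$ contains an edge $ve$ of $G$ such that exactly one of $\ell_v,\ell_e$ lies in the subtree of $j$. The vertex $v$ is in the bags of both leaves, and so it is in the bag of $i$. Thus the bag of $i$ blocks $D_i$, and Lemma 7 applies. ∎

## 4. Parity havens

For an integer $\kappa\ge1$ define
$$\gamma=2a+2,\qquad \Lambda=\frac{\eta\kappa}{\gamma},\qquad u=3\Big(a+\frac{2\gamma}{\eta}+1\Big),\qquad r=\frac{\eta\kappa}{4u},$$
$$r_j=r\Big(\frac{\eta}{24}\Big)^j\quad(0\le j\le4/\eta),\qquad m=\frac{16\kappa}{r_{4/\eta}},\qquad r_*=\frac{\eta\kappa}{m},\qquad M=2m+4u .$$
The integers $\gamma,u,m,M$ do not depend on $\kappa$, and $r_*\le r_j\le r<\Lambda$. Choose an integer constant $\kappa_0$ such that $r_*\ge8\lambda/\eta$ whenever $\kappa\ge\kappa_0$.

An *arc* is one of the following trails of $F^*$, with the stated *length*:

- a path $P_{ff'}$, of length $\operatorname{dist}(f,f')$;
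- a single edge, of length 1;
- an initial segment of a closed trail $\delta(x)$, of length 1.

In the last case a starting point is fixed for each $x$, and the whole trail is allowed. A set $S$ of arcs is *cheap* if $|S|\le M$ and its total length is at most $(1+8\eta)\kappa$.

For an edge set $D$, let $\mathcal A(D)=\{A\subseteq V(F):\delta(A)\subseteq D\}$. This is a vector space over $\mathbb F_2$. For a set $S$ of arcs, $\mathcal A(S)$ refers to the union of their edge sets.

A *$\kappa$-parity haven* consists of a linear map $\varphi_S:\mathcal A(S)\to\mathbb F_2$ for each cheap $S$, such that:

- **(P1)** $\varphi_S(V(F))=1$;
- **(P2)** $\varphi_{S'}$ extends $\varphi_S$ whenever $S\subseteq S'$;
- **(P3)** $\varphi_S(\{x\})=0$ when $S$ consists of the single arc $\delta(x)$.

There are polynomially many cheap sets, and these conditions are linear equations. So Gaussian elimination decides in polynomial time whether a $\kappa$-parity haven exists.

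**Proposition 9.** If $\kappa\ge\kappa_0$ and $F$ has a $\kappa$-sweep, then $F$ has no $\kappa$-parity haven.

The rest of this section proves the proposition. Suppose that both objects exist.

For a graph $Q$ whose vertices are faces, we measure length in the truncated pseudometric:
$$\|Q\|=\sum_{ff'\in E(Q)}\min\{\operatorname{dist}(f,f'),\Lambda\}.$$
Let $\operatorname{mst}(N)$ be the least length of a tree with vertex set $N$.

### Step 1. Extending the haven near a frame

A *pair* $(Z,A)$ consists of a set $Z$ of arcs and a set $A\subseteq V(F)$ such that the edge sets of the arcs in $Z$ sum to $\delta(A)$. Pairs form a vector space under coordinatewise symmetric difference. If $Z$ is cheap, put $\varphi(Z,A)=\varphi_Z(A)$. By (P2), $\varphi$ is linear on the pairs whose arcs lie in any one cheap set.

A *frame* is a connected graph $Q$ on a set of faces, with at most $2m$ edges and $\|Q\|\le(1+7\eta)\kappa$. Let
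$$S_Q=\{P_{ff'}: ff'\in E(Q),\ \operatorname{dist}(f,f')<\Lambda\}.$$
An arc is *short* for $Q$ if it has length at most $r$ and both its ends are within distance $r$ of $V(Q)$. The set $S_Q$ together with any $4u$ short arcs is cheap.

Let $W_Q$ be the space of pairs that use only short arcs and arcs of $S_Q$. Call such a pair *small* if it uses at most $u$ arcs outside $S_Q$.

**Lemma 10.** There is a unique linear map $\chi_Q:W_Q\to\mathbb F_2$ that agrees with $\varphi$ on small pairs. If $Q\subseteq Q'$ are frames, then $\chi_{Q'}$ extends $\chi_Q$.

*Proof.* For each face $f\notin V(Q)$ within distance $r$ of $V(Q)$, choose a short arc $\pi(f)$ from $f$ to $V(Q)$. For $f\in V(Q)$ put $\pi(f)=0$. If an arc $q$ is short or in $S_Q$, and has ends $f,f'$, define the formal sum of arcs
$$q^\circ=q+\pi(f)+\pi(f').$$
Let $(Z,A)\in W_Q$. By (F1), every face occurs an even number of times as an end of an arc of $Z$. Hence
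$$\sum_{q\in Z}q^\circ=Z. \tag{1}$$

The edge set of $q^\circ$ has odd degree only at faces in $V(Q)$. Consider all edge sets with this property, modulo the cuts and the edge sets of the arcs of $S_Q$. At most $2\kappa/\Lambda=2\gamma/\eta$ edges of the connected graph $Q$ are not represented in $S_Q$. By (F1), the quotient therefore has dimension at most $a+2\gamma/\eta=u/3-1$.

Choose at most $u/3-1$ of the sums $q^\circ$ whose classes span the classes of all of them. Add their arcs to $S_Q$, obtaining a set $S'$ with at most $u-3$ arcs outside $S_Q$. For each $q$ we can now fix a small pair
$$p_q=(q^\circ+Z_q,\,A_q)\qquad\text{with } Z_q\subseteq S'.$$

For $p=(Z,A)\in W_Q$, let $p'=p+\sum_{q\in Z}p_q$. By (1), $p'$ uses only arcs of $S'$. Thus the small pairs span $W_Q$, which gives uniqueness. Define
$$\chi_Q(p)=\varphi(p')+\sum_{q\in Z}\varphi(p_q).$$
This is linear, because $p\mapsto p'$ is linear and $S'$ is cheap.

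If $p$ is small, then $p$, $p'$ and the pairs $p_q$ with $q\in Z$ together use at most $u+3u$ arcs outside $S_Q$. So their arcs lie in one cheap set, and $\chi_Q(p)=\varphi(p)$.

Finally, a small pair for $Q$ is small for $Q'$. The last assertion follows by uniqueness. ∎

### Step 2. Nets and reference trees

Call $D$ *tame* if it is nonempty, is $\kappa$-thin, and has at most $\gamma$ components. Any $s\ge1$ faces of $\Phi(D)$ then lie on a tree of length at most
$$\kappa+\lambda s+\gamma\Lambda=(1+\eta)\kappa+\lambda s. \tag{2}$$

A *$\rho$-net* of $D$ is a maximal subset of $\Phi(D)$ with pairwise distances greater than $\rho$. For $r_*\le\rho\le r$, a $\rho$-net of a tame set has at most $8\kappa/\rho$ elements. Indeed, suppose it has $s\ge2$ elements. Walking around the tree from (2) gives
$$s\rho\le2(1+\eta)\kappa+2\lambda s\le4\kappa+s\rho/2 .$$

For each tame $D$, fix a *reference tree* $T_D$ as follows. Apply (2) to an $r_*$-net, which gives a tree of length at most $(1+2\eta)\kappa$. Attach each remaining face of $\Phi(D)$ to this tree as a leaf, by an edge of length at most $r_*$.

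Write $T(N)$ for the smallest subtree of a tree $T$ that contains $N$. Since $mr_*=\eta\kappa$,
$$\|T_D(N)\|\le(1+3\eta)\kappa\qquad\text{whenever } N\subseteq V(T_D),\ |N|\le m. \tag{3}$$

### Step 3. A linear map for each tame set

Let $D$ be tame. A set $N$ of faces is *dense* for $D$ if every face of $\Phi(D)$ is within distance $r$ of $N$. It is *good* for $D$ if moreover $|N|\le2m$ and $\operatorname{mst}(N)\le(1+6\eta)\kappa$.

For good $N$, take any tree $Q$ with vertex set $N$ and length at most $(1+6\eta)\kappa+\Lambda$. Every edge of $D$ is a short arc for $Q$. Regarding $\delta(A)$ as a set of single-edge arcs, define the linear map
$$\chi_N(A)=\chi_Q(\delta(A),A),\qquad A\in\mathcal A(D).$$

This does not depend on $Q$. By the exchange property of spanning trees, $Q$ can be turned into any given minimum spanning tree by single edge exchanges that never increase the length. The union of two consecutive trees is a frame, since $2\Lambda\le\eta\kappa$. By Lemma 10, consecutive trees give the same map.

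Adding a leaf to a minimum spanning tree and applying Lemma 10 gives
$$\chi_N=\chi_{N\cup\{f\}}\qquad\text{if both sets are good.} \tag{4}$$

Let $T$ be any reference tree. For $N\subseteq V(T)$, let $\operatorname{cl}_T(N)$ consist of $N$ and the vertices of degree at least 3 in $T(N)$. Then $|\operatorname{cl}_T(N)|\le2|N|$ and $\operatorname{mst}(\operatorname{cl}_T(N))\le\|T(N)\|$. By (3), $\operatorname{cl}_T(N)$ is good whenever $N$ is dense and $|N|\le m$.

If such a set has $|N|<m$, adding one vertex to it adds at most two vertices to its closure. The set in between is also good, since one new vertex increases $\operatorname{mst}$ by at most $\Lambda$. Passing from one dense set to another through their union, we obtain from (4):
$$\chi_{\operatorname{cl}_T(N)}\text{ is the same map on }\mathcal A(D)\text{ for all }N\subseteq V(T)\text{ that are dense for }D\text{ and have }|N|\le m/2. \tag{5}$$

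Let $\chi_D$ be this map for $T=T_D$. An $r$-net of $D$ is an admissible choice of $N$. By (P1), $\chi_D(V(F))=1$.

### Step 4. Consistency

**Lemma 11.** If $D_0\subseteq D$ are tame, then $\chi_D$ extends $\chi_{D_0}$.

*Proof.* Choose nested $r_j$-nets $N_0\subseteq N_1\subseteq\dots\subseteq N_{4/\eta}$ of $D_0$. Each has at most $m/2$ elements. The sum $\|T_D(N_j)\|+\|T_{D_0}(N_j)\|$ is nondecreasing in $j$, and by (3) it is at most $4\kappa$. So for some $j$ it increases by at most $\eta\kappa$ from $j$ to $j+1$. Fix this $j$.

Let $T$ be $T_D$ or $T_{D_0}$. We claim that every set $N'$ with
$$N_{j+1}\subseteq N'\subseteq\operatorname{cl}_T(N_{j+1})$$
is good for $D_0$. By (4) and (5), this implies that $\chi_D$ and $\chi_{D_0}$ both equal $\chi_{N_{j+1}}$ on $\mathcal A(D_0)$, which proves the lemma. Only the bound on $\operatorname{mst}(N')$ needs proof.

Build $T(N_j)$ by adding the points of $N_j$ one at a time. This splits it into $|N_j|$ edge-disjoint paths, possibly trivial, each starting in $N_j$. The rest of $T(N_{j+1})$ consists of pendant trees of total length at most $\eta\kappa$. Splice a walk around each pendant tree into a path through its attachment vertex.

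We obtain $|N_j|$ walks that start in $N_j$, together visit all of $N'$, and have total length at most
$$\|T(N_{j+1})\|+\eta\kappa\le(1+4\eta)\kappa .$$
Shortcut them to their vertices in $N'$. The result is a graph on $N'$, of no greater length, each of whose components meets $N_j$.

The two faces of any edge of $D_0$ are at distance at most 1. Hence the pairs of points of $N_{j+1}$ at distance at most $2r_{j+1}+1\le3r_{j+1}$ form a graph on $N_{j+1}$ with at most $\gamma$ components. Adding at most $|N_j|$ such pairs therefore reduces our graph on $N'$ to at most $\gamma$ components. The added length is at most
$$\frac{8\kappa}{r_j}\cdot3r_{j+1}=\eta\kappa .$$
Connecting the remaining components costs at most $\gamma\Lambda=\eta\kappa$. So $\operatorname{mst}(N')\le(1+6\eta)\kappa$. ∎

### Step 5. Removing the bound on the number of components

Call $A$ a *bond side* if $A$ and $V(F)\setminus A$ are both nonempty and connected in $F$. Then the only cuts contained in $\delta(A)$ are $\emptyset$ and $\delta(A)$. The components of $\delta(A)$ are linearly independent edge sets with all degrees even. By (F1), there are at most $a+1$ of them.

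So if $A$ is a bond side and $\delta(A)$ is $\kappa$-thin, we may define $\psi(A)=\chi_{\delta(A)}(A)$. Note that $\psi(A)+\psi(V(F)\setminus A)=1$.

**Lemma 12.** For each $\kappa$-thin $D$ there is a unique linear map $\psi_D:\mathcal A(D)\to\mathbb F_2$ that has $\psi_D(V(F))=1$ and agrees with $\psi$ on the bond sides in $\mathcal A(D)$.

*Proof.* Contract all edges of $F$ outside $D$, obtaining a connected multigraph $F'$. Then $\mathcal A(D)$ is the space of all subsets of $V(F')$.

Let $\tau$ be a spanning tree of $F'$. Deleting an edge of $\tau$ gives two bond sides, which we call *sides of $\tau$*. The whole vertex set, together with one side for each edge of $\tau$, is a basis of $\mathcal A(D)$. So exactly one linear map $\psi_\tau$ takes the value 1 on $V(F)$ and agrees with $\psi$ on the sides of $\tau$.

Let $\tau'$ arise from $\tau$ by one edge exchange, and let $A$ be a side of $\tau'$. At most two edges of $\tau$ lie in $\delta(A)$. Hence $A$ is a linear combination of $V(F)$ and two sides $A_1,A_2$ of $\tau$, not necessarily distinct.

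The set $D'=\delta(A_1)\cup\delta(A_2)$ contains $\delta(A)$. It is tame, because it has at most $2a+2=\gamma$ components. By Lemma 11, the linear map $\chi_{D'}$ agrees with $\psi$ on $A$, $A_1$ and $A_2$. It follows that $\psi_\tau(A)=\psi(A)$. Thus $\psi_\tau=\psi_{\tau'}$.

Any two spanning trees are connected by exchanges, and every bond side in $\mathcal A(D)$ is a side of some spanning tree. The common map $\psi_\tau$ is therefore the required one. ∎

By uniqueness, the maps $\psi_D$ are compatible under inclusion. By uniqueness and Lemma 11, $\psi_D=\chi_D$ when $D$ is tame.

### Step 6. The contradiction

For each set $A_i$ of the sweep, put $\Psi(A_i)=\psi_{\delta(A_i)}(A_i)$. If $i$ is an inner node, then $A_i$ and the sets of its children all lie in $\mathcal A(D_i)$. By linearity of $\psi_{D_i}$, the value $\Psi(A_i)$ is the sum of the values at the children. Consequently
$$1=\Psi(V(F))=\sum_{x\in V(F)}\Psi(\{x\}). \tag{6}$$

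Fix $x$. By (F2), $\delta(x)$ is tame. Let $Q$ be a frame that defines $\chi_{\delta(x)}$. Let $d_1,\dots,d_k$ be the edges of the trail $\delta(x)$, let $q_i$ be the arc formed by the first $i$ of them, and put $q_0=0$. All these arcs are short for $Q$, and in $W_Q$ we have
$$(d_1+\dots+d_k,\ \{x\})=(q_k,\ \{x\})+\sum_{i=1}^k(q_{i-1}+d_i+q_i,\ \emptyset).$$
Every pair on the right is small. The first has $\varphi$-value 0 by (P3), and the others have value 0 because their second coordinate is empty. So $\Psi(\{x\})=0$ for all $x$. This contradicts (6) and proves Proposition 9. ∎

## 5. Proof of Theorem 4

**The algorithm.** Compute the decomposition given by the structure theorem. Find the least integer $\kappa\ge\kappa_0$ for which no nontrivial $t$ has a $\kappa$-parity haven. By Lemma 8 and Proposition 9,
$$\kappa\le\kappa_0+(1+\eta)w+1,$$
and in integral mode also $\kappa\le\kappa_0+3\,\mathrm{fhw}(\mathcal H)+1$.

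For each nontrivial $t$ and each arc $q$, define a set $X_q$ that blocks $q$. If $q=P_{ff'}$, start with $X_{ff'}$. Otherwise start with $[\{x\}]$ for a vertex $x$ such that $q$ lies in $\delta(x)$. Then, for each ring edge $x_jx_{j+1}$ on $q$, add the set $[B_j]$ given by its vortex.

An arc has at most two ring edges at each disc. So $X_q$ has a cover whose weight exceeds the length of $q$ by at most $2a^2$.

Let $\mathcal F$ consist of all sets $[Y]$ with $Y\subseteq V(G)$ and $|Y|\le a+1$, together with all sets
$$X_{t,S}=[\Omega_t]\cup\bigcup_{q\in S}X_q\qquad(t\text{ nontrivial},\ S\text{ cheap}).$$
These sets are computed in polynomial time, with covers of weight at most $(1+8\eta)\kappa+a+2a^2M$. Since $\eta\le\varepsilon/24$, the stated weight bounds follow.

**Correctness.** Suppose some bramble is hit by no member of $\mathcal F$. For $X\in\mathcal F$, all members of the bramble that avoid $X$ lie in one component $\beta(X)$ of $G-X$. These components have three properties:

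- any two of them share a node, namely a hyperedge that meets a bramble member in each;
- $X\subseteq X'$ implies $\beta(X')\subseteq\beta(X)$;
- $[Y]\subseteq X$ implies that $\beta(X)$ avoids $Y$, because $\beta(X)$ contains an edge.

For each edge $tt'$ of the decomposition tree, $\beta([V_t\cap V_{t'}])$ avoids $V_t\cap V_{t'}$, so it lies strictly on one side. Orient the edge towards that side, and let $t$ be a sink.

Every $\beta(X)$ meets $V_t$. Otherwise it would lie strictly beyond some edge $tt'$, and would be disjoint from $\beta([V_t\cap V_{t'}])$. In particular $t$ is nontrivial, since otherwise $[V_t]\in\mathcal F$. We construct a $\kappa$-parity haven for $t$, which is a contradiction.

Define $\sigma:V_t\setminus\Omega_t\to V(F)$ as the identity on $V(F)$. For any other node $z$, let $\sigma(z)=x_j$ for some bag $B_j\ni z$ of its vortex. Thus every vortex node $z$ has $\sigma(z)=x_j$ for some $j$ with $z\in B_j$.

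Let $S$ be cheap and put $\beta=\beta(X_{t,S})$. Then $\beta$ avoids $\Omega_t$, and the definition of $X_q$ gives:
$$\text{if }\beta\text{ meets }B_j,\text{ then the ring edge }x_jx_{j+1}\text{ lies on no arc of }S. \tag{7}$$

Let $A\in\mathcal A(S)$. We claim that $\sigma(\beta\cap V_t)$ lies entirely inside $A$ or entirely outside $A$. Consecutive nodes of $V_t$ on a path in $\beta$ are joined by a link that avoids $X_{t,S}$. So it suffices to consider the two ends $z,z'$ of such a link.

- If $zz'$ is an edge of $G^0$, then $X_{t,S}$ does not block it. It therefore lies on no arc of $S$, and hence not in $\delta(A)$.
- Otherwise $z$ and $z'$ lie in a common bag $B_l$ of a vortex. The indices $j$ with $z\in B_j$ form an interval. By (7), the corresponding vertices $x_j$ are all on the same side of $A$. So $\sigma(z)$ is on the same side as $x_l$, and likewise so is $\sigma(z')$.

This proves the claim. Define $\varphi_S(A)=1$ if $\sigma(\beta\cap V_t)\subseteq A$, and $\varphi_S(A)=0$ otherwise. By the claim, $\varphi_S$ tests membership of one fixed vertex, so it is linear and satisfies (P1). Monotonicity of $\beta$ gives (P2).

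Finally, let $S$ consist of the arc $\delta(x)$. Then $x\notin\beta$, and by (7) no vortex node of $\beta$ is mapped to $x$. This gives (P3) and completes the proof. ∎

## 6. Proofs of Theorems 1–3

Let $K$ be the largest weight of a cover supplied with $\mathcal F$.

**Lemma 13.** From $\mathcal F$ one can compute in polynomial time a fractional hypertree decomposition of width at most $3K+2$. In integral mode it is a hypertree decomposition.

*Proof.* For a vertex set $U$, write $E(U)$ for the set of hyperedges that meet $U$, and $N(U)$ and $N[U]$ for its open and closed neighbourhoods. We recurse on pairs $(U,y)$, where $U$ is nonempty and connected, $y$ covers $N(U)$, and $|y|\le2K+1$.

Obtain $y'$ from $y$ by adding weight 1 to a hyperedge that meets $U$. Since $|y'|\le2K+2$, the connected sets $B$ with $y'(E(B))>K+1$ form a bramble. So we can find $X\in\mathcal F$, with cover $y_X$, such that every component $B$ of $\mathcal H-X$ has $y'(E(B))\le K+1$.

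Create a node with weighting $y'+y_X$, which has weight at most $3K+2$. Its bag consists of all vertices of $N[U]$ that this weighting covers. The bag contains $N(U)$, $X\cap U$, and at least one vertex of $U$.

Let $U'$ be a component of $U$ minus the bag, and let $B$ be the component of $\mathcal H-X$ that contains $U'$. Every vertex of $N(U')$ is in the bag and lies in $X\cup B$. It is therefore covered by $y'|_{E(B)}+y_X$, which has weight at most $2K+1$. Recurse on $U'$ with this weighting, and attach the result as a child.

By induction, this gives a tree decomposition of the primal graph on $N[U]$, with $N(U)$ in the root bag and at most $|U|$ nodes. All its bags lie in $N[U]$, so in integral mode the additional condition for hypertree decompositions holds. To finish, run the recursion on each component of $\mathcal H$ with $y=0$, and join the results under an empty root. ∎

**Proof of Theorem 2.** In integral mode, Theorem 4 and Lemma 13 give $\mathrm{hw}\le3K+2\le(9+3\varepsilon)\,\mathrm{fhw}+3C+2$. Rescale $\varepsilon$. ∎

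**Proof of Theorem 1.** Let OPT be the width in question. Use fractional mode for fhw, and integral mode for ghw and hw. Since $\mathrm{ghw}\le\mathrm{hw}$, Lemma 13 gives width at most
$$(3+3\varepsilon)\,\mathrm{OPT}+3C+2 .$$
This is at most $(3+4\varepsilon)\,\mathrm{OPT}$ unless OPT is below the constant $(3C+2)/\varepsilon$.

For bounded OPT we use known algorithms. For fixed $k$, a hypertree decomposition of width at most $k$ can be found in polynomial time if one exists [11]. Since $K_{h,h}$ has a $K_h$ minor, any $h$ distinct hyperedges of $\mathcal H$ share fewer than $h$ vertices. This is the *bounded multi-intersection property*. Under it, for fixed $k$ and $\varepsilon$, one can find in polynomial time a generalized hypertree decomposition of width at most $k$ whenever $\mathrm{ghw}\le k$, and a fractional one of width at most $k+\varepsilon$ whenever $\mathrm{fhw}\le k$ [10].

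Run these algorithms for all integers $k$ (for fhw, all multiples of $\varepsilon$) up to the first one that exceeds the constant above. Output the best decomposition found, and rescale $\varepsilon$. ∎

**Proof of Theorem 3.** We may assume that $\Gamma$ has $n\ge2$ vertices, none of them isolated. Adapting a construction of [7], replace every edge by $2n+1$ paths of length two, and regard the resulting graph as a hypergraph $\mathcal H$. Its incidence graph arises from $\Gamma$ by duplicating and subdividing edges, so it is $K_{\max(h,4)}$-minor-free.

Adding a three-vertex bag for each new vertex to an optimal tree decomposition of $\Gamma$ shows that $\mathrm{ghw}(\mathcal H)\le\mathrm{tw}(\Gamma)+1$. So Theorem 4, in integral mode, yields
$$K\le(1+\varepsilon)(\mathrm{tw}(\Gamma)+1)+C .$$

We claim that $K\ge\mathrm{tw}(\Gamma)+1$. Suppose not, so that $K<n$. By the duality theorem of Seymour and Thomas [16], $\Gamma$ has a family $\mathcal B$ of connected sets, any two of which intersect or are adjacent, that cannot be hit by $K$ vertices.

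Consider all sets that consist of some $B\in\mathcal B$ together with $n+1$ of the new vertices of each edge incident with $B$. These sets are connected in $\mathcal H$ and pairwise intersect, so they form a bramble. A member of $\mathcal F$ contains at most $K$ old vertices and at most $K$ new vertices, so it misses one of these sets. This contradicts Theorem 4 and proves the claim.

Thus $K-1$ approximates $\mathrm{tw}(\Gamma)$ within $1+2\varepsilon$, unless the treewidth is below a constant. That case is detected and solved exactly by Bodlaender's algorithm [4]. Rescaling $\varepsilon$ gives the first statement.

For the second statement, use Theorem 1 to find a generalized hypertree decomposition of $\mathcal H$ of width $k\le(3+\varepsilon)(\mathrm{tw}(\Gamma)+1)$. If $k\ge n$, output a single bag. Otherwise restrict the bags to $V(\Gamma)$, which leaves at most $k$ vertices in each. The ends of every edge of $\Gamma$ share a bag: if they did not, some bag would contain all $2n+1$ new vertices of that edge, and these cannot be covered by $k$ hyperedges. ∎

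It remains open whether the ratio in Theorem 1 can be lowered to $1+\varepsilon$. In our proof, the factor 3 is lost only in Lemma 13.

## References

1. I. Adler, G. Gottlob, M. Grohe. Hypertree width and related hypergraph invariants. *European J. Combin.* 28 (2007).
2. N. Bansal, S. W. Umboh. Tight approximation bounds for dominating set on graphs of bounded arboricity. *Inform. Process. Lett.* 122 (2017).
3. É. Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558.
4. H. L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. *SIAM J. Comput.* 25 (1996).
5. E. D. Demaine, M. Hajiaghayi, K. Kawarabayashi. Algorithmic graph minor theory: decomposition, approximation, and coloring. FOCS 2005.
6. U. Feige, M. Hajiaghayi, J. R. Lee. Improved approximation algorithms for minimum weight vertex separators. *SIAM J. Comput.* 38 (2008).
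7. F. V. Fomin, P. A. Golovach, D. M. Thilikos. Approximating acyclicity parameters of sparse hypergraphs. arXiv:0809.3646.
8. M. Gorsky, M. T. Seweryn, S. Wiederrecht. Polynomial bounds for the graph minor structure theorem. arXiv:2504.02532.
9. M. Gorsky, G. Stamoulis, D. M. Thilikos, S. Wiederrecht. Catching rats in $H$-minor-free graphs. SODA 2026; arXiv:2506.22857.
10. G. Gottlob, M. Lanzinger, R. Pichler, I. Razgon. Complexity analysis of generalized and fractional hypertree decompositions. *J. ACM* 68 (2021); arXiv:2002.05239.
11. G. Gottlob, N. Leone, F. Scarcello. Hypertree decompositions and tractable queries. *J. Comput. System Sci.* 64 (2002).
12. M. Grohe, D. Marx. Constraint solving via fractional edge covers. *ACM Trans. Algorithms* 11 (2014).
13. V. Korchemna, D. Lokshtanov, S. Saurabh, V. Surianarayanan, J. Xue. Efficient approximation of fractional hypertree width. FOCS 2024; arXiv:2409.20172.
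14. D. Marx, Mi. Pilipczuk, K. Węgrzycki. Weighted treewidth on minor-free graphs: combinatorics and approximation. arXiv:2612.17200.
15. N. Robertson, P. D. Seymour. Graph minors XVI. Excluding a non-planar graph. *J. Combin. Theory Ser. B* 89 (2003).
16. P. D. Seymour, R. Thomas. Graph searching and a min-max theorem for tree-width. *J. Combin. Theory Ser. B* 58 (1993).
17. P. D. Seymour, R. Thomas. Call routing and the ratcatcher. *Combinatorica* 14 (1994).
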